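\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath, amssymb, mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\ol}{\overline}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\hash}{\mathbin{\#}}

\begin{document}
\title[The values of the $sl(n)$ concordance homomorphisms]{A note on the values of the $sl(n)$ concordance homomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gornik's perturbation of Khovanov-Rozansky homology assigns to a knot a sequence of even integers $s_2, s_3, \ldots$.  We show that the sequences which occur are exactly those that are eventually arithmetic progressions.  Each of them occurs in every topological concordance class and with every value of the Ozsv\'ath-Szab\'o invariant $\tau$.  In particular $\tau, s_2, s_3, \ldots$ are linearly independent, as Lewark conjectured.
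\end{abstract}

\maketitle

\section{Introduction and statement of results}

Knot homologies have supplied many homomorphisms from the smooth concordance group to the integers, beginning with the invariant $\tau$ of Ozsv\'ath and Szab\'o \cite{OS} and the invariant $s$ of Rasmussen \cite{Ras1}.  Khovanov-Rozansky homology \cite{KR} supplies one for each $n \geq 2$.  After rescaling, these all agree on alternating and on quasipositive knots, so they are hard to tell apart.  In this note we find all the relations between them.

\subsection{Gornik's perturbation and the homomorphisms $s_n$}

All homology is taken with complex coefficients.  Gornik \cite{G} deformed the $sl(n)$ complex of a knot $K$ into a filtered complex whose homology has dimension $n$ and lies in homological degree $0$.  Lobb determined the shape of the filtration.

\begin{theorem}[Lobb \cite{L2}]
\label{lobb}
The associated graded space of Gornik's homology of $K$ has Poincar\'e polynomial
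\[ q^{s_n(K)} (q^{1-n} + q^{3-n} + \cdots + q^{n-1}) \]
for an even integer $s_n(K)$, and $s_n$ is a homomorphism on the smooth concordance group.
\end{theorem}

We keep this normalization, in which $s_2 = -s$.  By work of Lobb \cite{L1} and Wu \cite{Wu}, the smooth slice genus satisfies $2(n-1) g_*(K) \geq |s_n(K)|$, and positive knots have $s_n(K) = 2(1-n)g_*(K)$.

\subsection{Relations between the $s_n$}

Lobb \cite{L2} asked how the $s_n$ are related.  He put forward, tentatively, the conjectures that they are all proportional and that $s_n$ is divisible by $2(n-1)$.  Lewark showed that both fail for the pretzel knot $P(5,-3,2)$, which has $s_2 = s_3 = -2$.  The strongest independence result that we know of is also his, and its proof uses a computer.

\begin{theorem}[Lewark \cite{Lew}]
For each fixed $n \geq 4$, the four homomorphisms $\tau, s_2, s_3, s_n$ are linearly independent.  Moreover $\tau$ and $s_2$ are not linear combinations of $\{s_n\}_{n \geq 3}$, and $s_3$ is not a linear combination of $\{s_n\}_{n \geq 4}$.
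\end{theorem}

\begin{conjecture}[Lewark \cite{Lew}]
\label{conj}
The homomorphisms $\tau, s_2, s_3, s_4, \ldots$ are linearly independent.
\end{conjecture}

In the other direction, Rasmussen \cite{Ras2} proved that the reduced, unperturbed $sl(n)$ homology of a fixed knot is a regrading of its HOMFLY-PT homology once $n$ is large.  This suggests that the tail of the sequence $s_n(K)$ should be constrained.

\subsection{New results}

Call a sequence $(f_n)_{n \geq 2}$ \emph{eventually affine} if there are constants $a,b$ with $f_n = an + b$ for all sufficiently large $n$.  Our main theorem completes Theorem \ref{lobb} by identifying the joint image of all the $s_n$.

\begin{theorem}
\label{main1}
Let $(f_n)_{n \geq 2}$ be a sequence of even integers.  There is a knot $K$ with
\[ s_n(K) = f_n \quad \text{for all } n \geq 2 \]
if and only if $(f_n)$ is eventually affine.  In that case $K$ can be chosen in any given topological concordance class and with any given value $\tau(K) \in \Z$.
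\end{theorem}

The knots are built from twisted torus knots, on which we can calculate every $s_n$.  We write $\sigma_1, \ldots, \sigma_{m-1}$ for the positive generators of the braid group on $m$ strands.

\begin{theorem}
\label{main2}
Let $m \geq 2$, let $\ell > m^3$ be coprime to $m$, and suppose that the braid
\[ \sigma_1^{2N} (\sigma_1^{-1} \sigma_2^{-1} \cdots \sigma_{m-1}^{-1})^{\ell} \]
has positive writhe $w = 2N - (m-1)\ell$.  Then for all $n \geq 2$ its closure $K(m,\ell,N)$ satisfies
\[ s_n(K(m,\ell,N)) = (1-n)(w+m-1) + 2 \max(n-m+1, 0) . \]
\end{theorem}

Removing the linear term gives knots of small slice genus that are invisible to as many of the $s_n$ as we please.

\begin{corollary}
\label{basic}
For each $k \geq 1$ there is a knot $J_k$ with $g_*(J_k) = 1$ and $s_n(J_k) = 2\max(n-k,0)$ for all $n \geq 2$.
\end{corollary}

The next two corollaries come from the two directions of Theorem \ref{main1}.

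\begin{corollary}
\label{indep}
Conjecture \ref{conj} is true, even on topologically slice knots.  Indeed, for each of the homomorphisms $\tau, s_2/2, s_3/2, \ldots$ there is a topologically slice knot on which it takes the value $1$ while all the others vanish.
\end{corollary}

\begin{corollary}
\label{limit}
The limit $\lim_{n \to \infty} s_n(K)/(2-2n)$ exists and is an integer.  It defines a concordance homomorphism whose absolute value is at most $g_*(K)$, with equality for positive knots.
\end{corollary}

Lewark and Lobb \cite{LL1} defined a concordance homomorphism $\widetilde{s}_{p,\alpha}$ for each monic polynomial $p$ with distinct roots and each root $\alpha$ of $p$.  Our calculation applies to these as well.

\begin{corollary}
\label{potentials}
The polynomials $p$ of degree $n$ give at least $2^{n-2}$ distinct homomorphisms $\widetilde{s}_{p,\alpha}$.
\end{corollary}

Two earlier calculations guided the choice of knots.  Lewark's examples $P(2N-1,-3,2)$ are closures of $3$-braids with one long positive twist region.  For one of them, and for $3 \leq n \leq 10$, Lewark and Lobb \cite{LL2} found by computer that the relevant part of the complex is governed by $p'$ and $p''$.  The description of the stable homology of torus knots conjectured by Gorsky, Oblomkov and Rasmussen (see \cite{GOR, BGHW}) suggests that on $m$ strands the first $m-1$ derivatives should appear.  We prove what we need of this directly.  In doing so we use the idea, due to Rozansky \cite{Roz} and Hogancamp \cite{Hog}, that repeated twisting approximates a projector.

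\section{Proofs of results}

We assume familiarity with \cite{KR}, and we work with Soergel bimodules.  Fix $m \geq 2$ and let $R = \C[x_1, \ldots, x_m]$ with $\deg x_i = 2$.  Let $S \subset R$ be the ring of symmetric polynomials, and let $R^i$ be the ring of polynomials symmetric in $x_i, x_{i+1}$.  On a bimodule we write $f$ and $f'$ for left and right multiplication by $f \in R$.  Tensor product over $R$ is denoted by juxtaposition.

A \emph{Bott-Samelson bimodule} is a product of the bimodules $B_i = R \otimes_{R^i} R$.  A \emph{Soergel bimodule} is a summand of a finite sum of shifts of these.  Let $\mu : B_i \to R$ be multiplication, and define $b : R \to B_i$ by $b(1) = z \otimes 1 + 1 \otimes z$, where $z = (x_i - x_{i+1})/\sqrt{2}$.  The Rouquier complex $C(\beta)$ of a braid word $\beta$ is the product of the complexes
\[ C(\sigma_i) = [\, R \xrightarrow{\, b \,} B_i \,], \qquad C(\sigma_i^{-1}) = [\, B_i \xrightarrow{\, \mu \,} R \,] . \]
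Here $R$ is unshifted and sits in homological degree $0$, and $B_i$ is shifted so that the maps preserve the internal degree.  We suppress such shifts.  We use the following standard facts \cite{Soe, Rou, Kh, Hog}.

\begin{enumerate}
\item[(S1)] Up to homotopy equivalence, $C(\beta)$ depends only on the braid.  The variables at the two ends of a strand act on $C(\beta)$ by homotopic maps.
\item[(S2)] We have $B_i C(\sigma_i^{-1}) \simeq B_i[1] \simeq C(\sigma_i^{-1}) B_i$, where $B_i[1]$ sits in homological degree $-1$.  With $z = (x_1 - x_2)/\sqrt{2}$ and with $2k$ copies of $B_1$ in each line,
\begin{align*}
C(\sigma_1^{2k}) &\simeq [\, R \xrightarrow{\, b \,} B_1 \xrightarrow{z - z'} B_1 \xrightarrow{z + z'} \cdots \xrightarrow{z - z'} B_1 \,] , \\
C(\sigma_1^{-2k}) &\simeq [\, B_1 \xrightarrow{z - z'} B_1 \xrightarrow{z + z'} \cdots \xrightarrow{z - z'} B_1 \xrightarrow{\, \mu \,} R \,] .
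\end{align*}
\item[(S3)] The bimodule $E = {\rm End}_S(R) \cong R \otimes_S R$ is a summand of the Bott-Samelson bimodule of any reduced word for the longest permutation, and $E B_i \cong E \oplus E$.
\end{enumerate}

Now fix $n \geq 2$ and a monic polynomial $p(x) = \sum_{j=1}^n a_j x^j$ with distinct roots.  Thus $p(0) = 0$ and $a_1 \neq 0$.  We put $a_j = 0$ for $j > n$.  Up to a translation, Gornik's choice is $p(x) = (x+1)^n - 1$.  Take a variable $t$ of degree $2$ and set
\[ Q(x) = \sum_j a_j t^{n-j} x^j , \qquad W(x) = \int_0^x Q , \qquad \pi_i = \frac{W(x_i) - W(x_i')}{x_i - x_i'} . \]
Let $\Lambda$ be the exterior algebra on $\theta_1, \ldots, \theta_m$, and write $\theta_i^*$ for the contractions.  For a Soergel bimodule $B$, the module $B[t] \otimes \Lambda$ carries two differentials
\[ d_+ = \sum_i (x_i - x_i') \theta_i , \qquad d_- = \sum_i \pi_i \theta_i^* . \]
They anticommute because $\sum_i W(x_i)$ is symmetric.  The homology of $d_+$ is the Hochschild cohomology $\HH^*(B)[t]$, on which the left and right actions of $R$ agree.  In particular $\HH^0(B)$ is the centre of $B$.

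\begin{definition}
We define additive functors from Soergel bimodules to $R[t]$-modules by
\[ G(B) = {\rm coker} \big( d_- : \HH^1(B)[t] \to \HH^0(B)[t] \big) , \qquad F(B) = G(B) / x_1 G(B) . \]
They inherit the grading of $B[t]$, and we apply them to complexes term by term.
\end{definition}

Let $\ol{\Lambda} \subset \Lambda$ be the subalgebra generated by the elements $\theta_i - \theta_1$.  Since $\sum_i (x_i - x_i') = 0$ on $B$, both differentials preserve $B[t] \otimes \ol{\Lambda}$.  Writing $\ol{\HH}{}^*(B) = H(B \otimes \ol{\Lambda}, d_+)$, we have $\HH^*(B) = \ol{\HH}{}^*(B) \oplus \theta_1 \ol{\HH}{}^*(B)$.  We put
\[ V^*(B) = \ol{\HH}{}^*(B) / x_1 \ol{\HH}{}^*(B) , \]
which depends on neither $n$ nor $p$.  The next two results are forms of known comparisons \cite{Ras2, Web, Bec, LL1}.

\begin{lemma}
\label{resolution}
The complex $(\HH^*(B)[t], d_-)$ is a resolution of $G(B)$, and $(V^*(B)[t], d_-)$ is a resolution of $F(B)$.
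\end{lemma}

\begin{proof}
The $R$-module $\HH^*(B)$ is free, by \cite[Proposition 4.6]{Ras2}; see also \cite{WW}.  So the first complex is a complex of length $m$ of finitely generated free $R[t]$-modules.  Multiplication by $\theta_i$ is a null-homotopy for $Q(x_i)$.  Hence the homology is killed by the regular sequence $Q(x_1), \ldots, Q(x_m)$.  If the homology in positive degrees were non-zero, then localizing at a minimal prime of its support would contradict the acyclicity lemma \cite[Lemma 20.11]{Eis}.

The second complex has length $m-1$ and is free over $\C[t, x_2, \ldots, x_m]$.  As $Q(0) = 0$, multiplication by $\theta_i - \theta_1$ is a null-homotopy for $Q(x_i)$ when $i \geq 2$, and the same argument applies.  The homology in degree $0$ is $F(B)$ because $d_-(\theta_1 y) = Q(x_1) y$ is divisible by $x_1$ for $y \in \HH^0(B)$.
\end{proof}

The reduced homology of a knot $K$ for the pair $(p,0)$ is $1$-dimensional and lies in homological degree $0$ \cite[Section 2.1]{LL1}.  We write $s_p(K)$ for its quantum filtration degree, so that $s_p = 2(n-1) \widetilde{s}_{p,0}$.

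\begin{proposition}
\label{dictionary}
Suppose that the $m$-strand braid $\beta$ has writhe $w$ and closes to a knot $K$.  Then $H^*F(C(\beta))$ modulo $\C[t]$-torsion is a free $\C[t]$-module of rank $1$, lying in homological degree $0$.  If its generator has degree $e$ then
\[ s_p(K) = (1-n)(w+m-1) + e . \]
For $p(x) = (x+1)^n - 1$ we have $s_p = s_n$.
\end{proposition}

\begin{proof}
Carry out the construction of \cite{KR} over $\C[t]$ with potential $W$, as in \cite{Kra}.  To a resolution of the open braid it assigns a Koszul factorization $M$, built on a regular sequence whose quotient is $B[t]$ for the corresponding Bott-Samelson bimodule $B$.  The projections $M \to B[t]$ carry the edge maps $\chi_0, \chi_1$ to non-zero multiples of $b, \mu$.

Closing the braid turns $B[t]$ into $B[t] \otimes \Lambda$ with differential $d_+ \pm d_-$.  It turns the projection into a quasi-isomorphism, since the kernel is already acyclic for the part of the differential that lowers the Koszul degree of $M$.  By Lemma \ref{resolution}, the homology of the closed resolution is therefore naturally $G(B)$.

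So $G(C(\beta))$, shifted by $(1-n)(w+m)$, is the Khovanov-Rozansky complex over $\C[t]$.  Its terms are graded free modules over $\C[t,x_1]/Q(x_1)$ \cite{Kra, LL2}, and setting $t=1$ gives the filtered complex for $p$.  Setting $x_1 = 0$ as well, and shifting by a further $n-1$, gives the reduced complex.  This proves all but the last claim.

For that, let $A$ be the complex over $\C[h]$ whose potential has derivative $x^n - h$.  It is graded free over $\C[h,x_1]/(x_1^n - h) = \C[x_1]$.  The substitution $h \mapsto t^n$, $x_i \mapsto x_i + t$ shows that $F(C(\beta))$, shifted by $(1-n)(w+m)$, is $A$ with $x_1$ renamed $t$.  Now $A$ is the sum of one free module of rank $1$ and of complexes $\C[x_1] \to \C[x_1]$ given by powers of $x_1$.  The latter become acyclic in Gornik's complex $A/(x_1^n - 1)$.  Hence $e + (1-n)(w+m)$ is the lowest degree in Gornik's homology, which is $s_n(K) - n + 1$.
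\end{proof}

We can now prove the easier direction of Theorem \ref{main1}.  The operators $d_r$ in the proof are Rasmussen's differentials \cite{Ras2}.

\begin{proposition}
\label{affine}
For every knot $K$ the sequence $s_n(K)$ is eventually affine.
\end{proposition}

\begin{proof}
Write $K$ as the closure of $\beta$, and let $V = V^*(C(\beta))$ with the differential $d$ induced from $C(\beta)$.  Besides its homological degree, $V$ has an exterior degree $k$ and an internal degree $j$, where we give each $\theta_i$ internal degree $0$.  The homology $\ol{H} = H(V,d)$ is finitely generated over $R$.  Since $K$ is a knot, (S1) shows that every $x_i$ acts on it as $x_1$ does, namely by zero.  So $\ol{H}$ is finite-dimensional.

For $p(x) = (x+1)^n - 1$ we have
\[ d_- = \sum_{r \geq 1} \binom{n}{r} t^{n-r} d_r , \]
where $d_r$ is independent of $n$, lowers $k$ by $1$, and raises $j$ by $2r$.  Grade $V[t]$ by $j + 2nk$, with $t$ in degree $2$.  By Lemma \ref{resolution}, the total complex of $(V[t], d, d_-)$ is quasi-isomorphic to $F(C(\beta))$ as a complex of graded $\C[t]$-modules.

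Choose a homogeneous deformation retraction of $(V,d)$ onto $\ol{H}$, with inclusion $f$, projection $g$ and homotopy $\eta$.  Since $\eta d_-$ is nilpotent, the homological perturbation lemma replaces the total complex by $\ol{H}[t]$ with differential $\sum_{i \geq 0} \pm g \, d_- (\eta d_-)^i f$.  A composite $g \, d_{r_0} \eta \cdots \eta \, d_{r_i} f$ raises $j$ by $2(r_0 + \cdots + r_i)$, so only finitely many of these composites are non-zero.  At $t = 1$ the differential is therefore an endomorphism $D(n)$ of $\ol{H}$ whose matrix entries are polynomials in $n$.

Take a homogeneous basis of $\ol{H}$, ordered so that the degrees $j_\nu + 2n k_\nu$ are non-decreasing in $\nu$ for all large $n$.  Let $U_\nu$ be the span of the first $\nu$ basis vectors.  The number $e$ of Proposition \ref{dictionary} is the least degree of a non-torsion class.  So for large $n$ we have $e = j_\nu + 2n k_\nu$, where $\nu$ is the least index with
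\[ \dim (U_\nu \cap \ker D(n)) > \dim (U_\nu \cap {\rm im}\, D(n)) . \]
Both sides are determined by ranks of submatrices of $D(n)$, and these ranks are constant for large $n$.  Hence $\nu$ is eventually constant.
\end{proof}

We turn to Theorem \ref{main2}, which we prove for general $p$.  The answer involves the number
\[ \epsilon = n - \max \{ j : 1 \leq j < m, \; a_j \neq 0 \} , \]
which equals $\max(n-m+1,0)$ for Gornik's choice.  It enters through the bimodule $E$.

\begin{lemma}
\label{flag}
The $R[t]$-module $G(E)$ is generated by the identity map of $R$, and its annihilator $I$ satisfies
\[ I + (x_1, \ldots, x_m) = (t^\epsilon, x_1, \ldots, x_m) . \]
\end{lemma}

\begin{proof}
The centre of the bimodule $E$ is ${\rm End}_R(R) = R$.  The $1$-cocycles for $d_+$ are the elements $\sum_i D(x_i) \theta_i$, where $D : R \to E$ is a derivation.  The map $d_-$ sends such an element to $D(\mathbf{W})$, where $\mathbf{W} = \sum_i W(x_i) \in S[t]$.  Use the coordinates $u_j = \frac{1}{j} \sum_i x_i^j$, $1 \leq j \leq m$, on $S$.  We claim that $I$ is generated by the $\partial \mathbf{W} / \partial u_j$.

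For $f \in S$ and $r \in R$, the equation $D(fr) = D(rf)$ shows that $D(f)$ commutes with $r$.  So $D$ restricts to a derivation $S \to R$, and $D(\mathbf{W}) = \sum_j D(u_j) \, \partial \mathbf{W} / \partial u_j$.  Conversely, choose a basis of $R$ over $S$ and let $\nabla_j : R \to R$ apply $\partial / \partial u_j$ to the coefficients.  Then $D(r) = [\nabla_j, r]$ is a derivation $R \to E$ with $D(\mathbf{W}) = \partial \mathbf{W} / \partial u_j$.  This proves the claim.

The chain rule gives $Q(x_i) = \sum_j x_i^{j-1} \, \partial \mathbf{W} / \partial u_j$ for every $i$.  So the generators of $I$ are the coefficients of the remainder of $Q(x)$ on division by $\prod_i (x - x_i)$.  When all $x_i$ are set to zero this remainder becomes $\sum_{j < m} a_j t^{n-j} x^j$.
\end{proof}

Put $\gamma = \sigma_1^{-1} \cdots \sigma_{m-1}^{-1}$ and $C_\ell = C(\gamma^\ell)$.  This complex lives in degrees $-(m-1)\ell, \ldots, 0$.  Its term in degree $0$ is a subcomplex $R$, and its other terms are sums of Bott-Samelson bimodules with at least one factor.  We call such Bott-Samelson bimodules \emph{proper}.  We also need the complex
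\[ Y = [\, B_1 \xrightarrow{z - z'} B_1 \xrightarrow{z + z'} B_1 \xrightarrow{z - z'} \cdots \,] \]
in degrees $0, 1, 2, \ldots$, together with the chain map $b : R \to Y$.

\begin{definition}
Let $v \in H^0 F(C_\ell)$ be the class of $1 \in R$, and let $y \in H^0 F(Y C_\ell)$ be its image under $b \otimes 1$.
\end{definition}

Theorem \ref{main2} will follow once we know that the annihilator of $y$ in $\C[t]$ is $(t^\epsilon)$.  Internal gradings play no part in this, so we ignore them until the proof of the theorem.  For one inclusion we map $Y$ to a periodic complex made of copies of $E$, which resembles the one-column projector of Abel and Hogancamp \cite{AH}.

\begin{proposition}
\label{lower}
The annihilator of $y$ in $\C[t]$ is contained in $(t^\epsilon)$.
\end{proposition}

\begin{proof}
Declare $x_1, \ldots, x_m$ to be orthonormal, and let $z_1, \ldots, z_{m-1}$ be an orthonormal basis for the real span of the $x_i - x_j$.  Let $Z$ be the $2$-periodic complex whose even and odd terms are the even and odd parts of $E \otimes \bigwedge(\xi_1, \ldots, \xi_{m-1})$, with differential
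\[ d_Z = \sum_j \big( (z_j - z_j') \xi_j + (z_j + z_j') \xi_j^* \big) . \]
We have $d_Z^2 = \sum_j (z_j^2 - z_j'^2) = 0$ because $\sum_j z_j^2 \in S$.  The formula for $d_Z$ is preserved when the same orthogonal change of basis is applied to the $z_j$ and the $\xi_j$.

We first show that $Z B_i = Z \otimes_{R^i} R$ is contractible for every $i$.  Choose the basis with $z_1 = (x_i - x_{i+1})/\sqrt{2}$, so that $z_j \in R^i$ for $j \geq 2$.  Define $\partial_i \in E$ by $\partial_i(f + g z_1) = g$ for $f, g \in R^i$.  Then $z_1 \partial_i + \partial_i z_1 = 1$.  Let $\rho : E \to E$ be composition on the right with $\partial_i$.  This is a map of $(R, R^i)$-bimodules, and $z_1' \rho + \rho z_1' = 1$.  The operator $\zeta = \xi_1^* - \xi_1$ squares to $-1$.  It anticommutes with $\xi_1 + \xi_1^*$, and with $\xi_j$ and $\xi_j^*$ for $j \geq 2$.  The $j=1$ term of $d_Z$ is $z_1 (\xi_1 + \xi_1^*) + z_1' \zeta$, so
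\[ d_Z (\rho \zeta) + (\rho \zeta) d_Z = (z_1' \rho + \rho z_1') \zeta^2 = -1 . \]
Thus $Z B_i$ is contractible.  It follows that $ZB$ is contractible for every proper $B$.  Hence the inclusion $Z \to Z C_\ell$ induces an isomorphism $H^0 F(Z) \cong H^0 F(Z C_\ell)$.

Now take $i = 1$, so that $z_1 = z$, and define $\phi : B_1 \to E$ by $\phi(f \otimes g) = f \partial_1 g$.  Its image is killed by $z_j - z_j'$ for $j \geq 2$.  So the maps $\phi \otimes 1$ in even degrees and $\phi \otimes \xi_1$ in odd degrees form a chain map $Y \to Z$.  Since $\phi(b(1))$ is the identity, this chain map sends $y$ to the class of ${\rm id} \otimes 1$ in $H^0 F(Z C_\ell) \cong H^0 F(Z)$.

The differential of $F(Z)$ is $2 \sum_j z_j \xi_j^*$.  By Lemma \ref{flag}, projection to exterior degree $0$ therefore gives a map
\[ H^0 F(Z) \longrightarrow F(E) / (z_1, \ldots, z_{m-1}) F(E) = \C[t] / (t^\epsilon) , \]
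and this takes the class of ${\rm id} \otimes 1$ to $1$.
\end{proof}

The opposite inclusion needs two lemmas about the negative full twist $\gamma^m$.  Put $c = \binom{m}{2}$, and let $\delta$ be a negative word of length $c$ for the negative half twist, so that $\delta^2 = \gamma^m$ as braids.

\begin{lemma}
\label{stable}
If $\ell \geq mk$ and $B$ is proper, then $B C_\ell$ and $C_\ell B$ are homotopy equivalent to complexes supported in homological degrees $\leq -2k$.
\end{lemma}

\begin{proof}
For each $i$, the braid $\delta$ has a negative word that begins with $\sigma_i^{-1}$ and another that ends with it.  Since $\delta^2$ is central, it follows that $\gamma^m = \sigma_i^{-2} \alpha$ for a negative word $\alpha$ commuting with $\sigma_i$.  So $\gamma^\ell$ has a negative word that begins with $\sigma_i^{-2k}$ and another that ends with it.  Choose $i$ to match the factor of $B$ next to $C_\ell$, and apply (S1) and (S2).
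\end{proof}

\begin{lemma}
\label{bottom}
Every chain map $R[2c] \to C(\delta) C(\delta)$ takes values in a summand of the term of degree $-2c$ that is isomorphic to a sum of copies of $E$.
\end{lemma}

\begin{proof}
For a permutation $\omega$, write $R_\omega$ for $R$ with its right action twisted by $\omega$.  The map $\mu : B_i \to R$ is onto, with kernel $R_{(i,i+1)}$.  All these bimodules are free on each side.  So the kernel of the first differential of $C(\delta)$ is isomorphic to $R_{\omega_0}$, where $\omega_0$ is the longest permutation.

By (S3), the first term of $C(\delta)$ is a Bott-Samelson bimodule $B \cong E \oplus B'$.  Over the field of fractions of $R$, the bimodule $B$ splits into one $R_\omega$ for each subword of $\delta$, and only the whole word gives $\omega_0$.  Over the same field $E$ contains every $R_\omega$ once, so $B'$ does not contain $R_{\omega_0}$.  As $B'$ is torsion-free, it receives no non-zero map from $R_{\omega_0}$.  Hence the kernel above lies in $E$.

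It follows that the kernel of the first differential of $C(\delta) C(\delta)$ lies in $EB$.  This is a sum of copies of $E$ by (S3).
\end{proof}

\begin{proposition}
\label{upper}
If $\ell > m^3$ then $t^\epsilon y = 0$.
\end{proposition}

\begin{proof}
Let $\sK$ be the bounded homotopy category of Soergel bimodules, and let $\sN$ be the thick subcategory generated by the proper Bott-Samelson bimodules.  This is a two-sided tensor ideal, so the Verdier quotient $\sK / \sN$ is monoidal.  Every Rouquier complex is isomorphic to $R$ in the quotient.  Using the inclusions $C_j = C_j R \subset C_{j+1}$, define
\[ \sH^*(X) = \varinjlim_j H^* F(X C_j) . \]
This is a cohomological functor from $\sK$ to $R[t]$-modules.  It vanishes on $\sN$ by Lemma \ref{stable}, so it factors through $\sK / \sN$.

The class of $1$ in $\sH^0(R)$ is killed by $x_1$.  It is also killed by each $x_i - x_{i+1}$, which is a multiple of $\mu b$ and so factors through $B_i$.  For a morphism $f : R[2c] \to X$, write $[f] \in \sH^{-2c}(X)$ for the image of this class.  Then $[f]$ is killed by all the $x_i$.

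Let $\psi : R[2] \to C(\sigma_1^{-2})$ be the map $b$ into the leftmost term of the model in (S2).  It is a quasi-isomorphism of complexes of bimodules, and hence so is $\psi^{\otimes c}$.  Let $X$ be the model for $C(\sigma_1^{-2c})$ in (S2).  Then $\psi^{\otimes c} : R[2c] \to X$ maps $R$ isomorphically onto $\ker(z - z') = b(R)$.  So it is a non-zero scalar multiple of the map $b$ into the leftmost term of $X$.

We claim that $t^\epsilon [\psi^{\otimes c}] = 0$.  For a braid $g$, consider
\[ \psi_g : R[2] \simeq C(g) \, R[2] \, C(g^{-1}) \xrightarrow{1 \otimes \psi \otimes 1} C(g \sigma_1^{-2} g^{-1}) . \]
In $\sK / \sN$ we have $C(g^{\pm 1}) \cong R$, so $\psi_g$ differs from $\psi$ by an isomorphism of the targets and an automorphism $\lambda$ of $R$.  The interchange law gives $\psi \circ \lambda[2] = (\lambda \otimes 1) \circ \psi$.  So in fact $\psi_g$ is $\psi$ followed by an isomorphism of $\sK / \sN$.

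The braid $\delta^2$ is a product of $c$ conjugates of $\sigma_1^{-2}$, one for each pair of strands.  Tensoring the corresponding maps $\psi_g$ gives a chain map
\[ \Psi : R[2c] \longrightarrow C(\delta) C(\delta) , \]
which in $\sK / \sN$ is $\psi^{\otimes c}$ followed by an isomorphism.  So $[\Psi]$ and $[\psi^{\otimes c}]$ have the same annihilator.  By Lemmas \ref{bottom} and \ref{flag} this annihilator contains $I$.  It also contains all the $x_i$, and so it contains $t^\epsilon$, as claimed.

It remains to pass from the limit back to $C_\ell$.  For $j \geq \ell$, the quotient $X C_{j+1} / X C_j$ has a finite filtration whose subquotients are complexes $X C_j B[i]$ with $B$ proper and $i \geq 1$.  Since $\ell \geq m(c+1)$, Lemma \ref{stable} shows that these are equivalent to complexes in degrees $\leq -2c-3$.  Hence $H^{-2c} F(X C_\ell) \cong \sH^{-2c}(X)$.  So $t^\epsilon$ kills the image of $v$ under $b \otimes 1 : C_\ell \to X[-2c] \, C_\ell$.

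Finally, $b \mu$ is multiplication by $z + z'$ on $B_1$.  So there is a chain map $X[-2c] \to Y$ which is the identity on each copy of $B_1$ and is $b$ on $R$.  It takes the image of $v$ just considered to $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The $R[t]$-module $H^0 F(C_\ell)$ is generated by $v$, and the $x_i$ act on it by zero.  The closure of $\gamma^\ell$ is a knot, so this module has rank $1$ over $\C[t]$ by Proposition \ref{dictionary}.  It is therefore the free module $\C[t] v$, with $v$ in degree $0$.

Let $Y_N$ be the quotient of $Y$ by its terms of degree $\geq 2N$.  The kernel of $Y C_\ell \to Y_N C_\ell$ lives in degrees $\geq 2N - (m-1)\ell > 0$.  So $H^0 F(Y C_\ell)$ injects into $H^0 F(Y_N C_\ell)$.  By Propositions \ref{lower} and \ref{upper}, the image $y_N$ of $y$ has annihilator $(t^\epsilon)$.

By (S2) we have $C(\sigma_1^{2N}) \simeq [\, R \xrightarrow{\, b \,} Y_N \,]$ with $R$ unshifted.  This gives an exact sequence
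\[ H^0 F(C(\sigma_1^{2N} \gamma^\ell)) \longrightarrow \C[t] v \longrightarrow H^0 F(Y_N C_\ell) , \]
in which the first map preserves the internal degree and the second sends $v$ to $\pm y_N$.  The image of the first map is thus $t^\epsilon \C[t] v$.  Its source has rank $1$, so its kernel is the torsion submodule.  Proposition \ref{dictionary} now gives
\begin{equation}
\label{formula}
s_p(K(m,\ell,N)) = (1-n)(w+m-1) + 2\epsilon .
\end{equation}
The theorem is the case $p(x) = (x+1)^n - 1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{basic}]
Let $J_1$ be the left-handed trefoil.  For $k \geq 2$ put $m = k+1$, choose $\ell$ and $N$ as in Theorem \ref{main2}, and let
\[ J_k = K(m,\ell,N) \hash T_{m,\ell} \hash (-T_{2,2N+1}) . \]
Here $T_{a,b}$ is the positive torus knot, and the minus sign denotes the concordance inverse.  Since $w + m - 1 = 2N - (m-1)(\ell-1)$, the two torus knots cancel the linear term in Theorem \ref{main2}.  So $s_n(J_k)$ is as stated, and $J_k$ is not slice.

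One oriented band, running alongside the twist region $\sigma_1^{2N}$, turns $K(m,\ell,N)$ into $(-T_{m,\ell}) \hash T_{2,2N}$.  A second turns this into $(-T_{m,\ell}) \hash T_{2,2N+1}$.  Hence $g_*(J_k) = 1$.
\end{proof}

To control $\tau$ in Theorem \ref{main1} we need its values on these knots.

\begin{lemma}
\label{tau}
The homomorphism $\tau + s_2/2$ vanishes on every $J_k$.
\end{lemma}

\begin{proof}
It vanishes on torus knots.  So by Theorem \ref{main2} it is enough to show that $K = K(m,\ell,N)$ has $2\tau(K) = w + m - 1$ when $m \geq 3$.  Recall that if two knots differ by $r$ oriented bands, then their values of $2\tau$ differ by at most $r$ \cite{OS}.  Deleting the $2N$ positive crossings from the braid leaves $-T_{m,\ell}$, so
\[ 2\tau(K) \leq 2N - (m-1)(\ell-1) = w + m - 1 . \]

On the other hand, we can delete $r = (m-1)\ell - m - 3$ negative crossings so as to leave $\sigma_1^{2N} \sigma_1^{-1} \sigma_2^{-1} \sigma_1^{-2} \gamma$.  This destabilizes to the $3$-braid $\sigma_1^{2N-1} \sigma_2^{-1} \sigma_1^{-3} \sigma_2^{-1}$, whose closure is $P(2N-1,-3,2)$.  That knot is quasi-alternating \cite{CK}, so it has $2\tau = s$ \cite{MO}, and it has $s = 2N - 4$ by \cite[Theorem 4]{Lew}.  Hence $2\tau(K) \geq 2N - 4 - r = w + m - 1$.
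\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The condition is necessary by Proposition \ref{affine}.  Conversely, let $(f_n)$ be an eventually affine sequence of even integers, and put $f_0 = f_1 = 0$.  The integers $\lambda_k = (f_{k+1} - 2f_k + f_{k-1})/2$ vanish for large $k$.  We have
\[ f_n = \sum_{k \geq 1} 2 \lambda_k \max(n-k,0) , \]
since both sides vanish at $n = 0,1$ and have the same second differences.  So the connected sum of the knots $\lambda_k J_k$ realizes $(f_n)$.

Next let $\tau_0 \in \Z$.  Hedden and Ording \cite{HO} showed that the $2$-twisted positive Whitehead double $H$ of the right-handed trefoil has $\tau(H) = 0$ and $s(H) = 2$.  So $(\tau + s_2/2)(H) = -1$.  Put $\kappa = -\tau_0 - f_2/2$.  By Proposition \ref{affine} the sequence $f_n - \kappa s_n(H)$ is eventually affine, so it is realized by a sum $J$ of multiples of the $J_k$.  Then $K_0 = J \hash \kappa H$ has $s_n(K_0) = f_n$ for all $n$, and $\tau(K_0) = \tau_0$ by Lemma \ref{tau}.

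Finally let $L$ be any knot.  Borodzik and Feller \cite{BF} proved that every knot is topologically concordant to a strongly quasipositive knot.  Choose such a knot $L'$ in the class of $L \hash (-K_0)$, and let $g$ be its genus.  A strongly quasipositive knot of genus $g$ has $\tau = g$ and $s_n = 2(1-n)g$ for all $n$; see \cite{Lew}.  The untwisted positive Whitehead double $L''$ of the right-handed trefoil is strongly quasipositive of genus $1$ \cite{Rud}, and it is topologically slice \cite{Fr}.  So
\[ K = K_0 \hash L' \hash (-g L'') \]
is topologically concordant to $L$, and has the same $\tau$ and the same $s_n$ as $K_0$.
\end{proof}

We end with the remaining corollaries.

\begin{proof}[Proof of Corollaries \ref{indep} and \ref{limit}]
A sequence with at most one non-zero term is eventually affine, which gives Corollary \ref{indep}.  If $s_n(K) = an + b$ for large $n$, then $a$ is even and the limit in Corollary \ref{limit} is $-a/2$.  Additivity, the genus bound, and its sharpness on positive knots all pass to the limit.
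\end{proof}

\begin{proof}[Proof of Corollary \ref{potentials}]
For a subset $A \subseteq \{2, \ldots, n-1\}$, let $p(x) = x^n + x + \eta \sum_{j \in A} x^j$, with $\eta \neq 0$ so small that the roots are distinct.  Let $2 \leq j \leq n-1$ and take $m = j+1$.  Then $\epsilon = n - j$ if and only if $j \in A$.  So by \eqref{formula} the homomorphism $\widetilde{s}_{p,0}$ determines $A$.
\end{proof}

\end{document}
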